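\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wS}{\widetilde S}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\dbar}{\overline\partial}

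\begin{document}
\title{Rigidity of N\'eron--Tate heights in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A section of a polarized abelian scheme over $\Qbar$ defines a real function on
the algebraic points of the base: the N\'eron--Tate height of its
specializations. We prove that this function determines the abelian scheme, the
polarization and the section up to isogeny, provided that no non-zero
endomorphism makes the section constant. There is no restriction on the
dimension of the base or of the fibers. We also show that the height pairings of
independent sections are algebraically independent functions, whose values are
dense in a non-empty open set. For families over the projective line, the heights
on any set of rational points of positive density already determine the family.
The proofs recover the Betti form from the heights and then lift the monodromy of
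the section to a Heisenberg group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth, irreducible, quasi-projective variety over $\Qbar$ and let
$\cA\to S$ be an abelian scheme with a section $P$. A symmetric line bundle $L$
on $\cA$ gives a N\'eron--Tate height $\hat h_L$ on each fiber, and hence a
function
\[
 S(\Qbar)\to\RR,\qquad t\mapsto\hat h_L(P(t)).
\]
If $S$ is a curve, this is a Weil height up to a bounded function, by theorems of
Tate \cite{Tate} and Green \cite{Green}. Up to bounded functions it therefore
retains little of $\cA$. On a rational curve, for example, it retains a single
number.

We show that the exact function retains everything. Of course it cannot detect a
factor of $\cA$ in which $P$ is torsion, and a factor in which $P$ is constant
may contribute only an additive constant. The following definition removes such
factors.

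\begin{definition}\label{def:faithful}
A section $Q$ of $\cA$ is \emph{constant} if there are an abelian variety $B_0$
over $\Qbar$ and a homomorphism $B_0\times S\to\cA$ such that a positive multiple
of $Q$ is the image of a point of $B_0(\Qbar)$. A section $P$ is \emph{faithful}
if $f(P)$ is non-constant for all non-zero $f\in\End(\cA/S)$.
\end{definition}

Torsion sections are constant. If the generic fiber of $\cA$ is simple and not
isotrivial, then every section of infinite order is faithful. In general, a
multiple of any section is the sum of a constant section and a faithful section
of an abelian subscheme; see Lemma~\ref{lem:decomp}.

Let $\cN(\cA)$ be the tensor product with $\RR$ of the group of symmetric line
bundles on $\cA$ that are rigidified along the zero section. This is the real
N\'eron--Severi space of $\cA/S$. We define $\hat h_\lambda$ for
$\lambda\in\cN(\cA)$ by linearity.

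\begin{theorem}\label{thm:rigid}
For $i=1,2$ let $\cA_i\to S$ be a non-zero abelian scheme, $L_i$ a symmetric and
relatively ample line bundle on $\cA_i$, and $P_i$ a faithful section. Suppose
that there are $a,a'\in\RR$ with
\begin{equation}\label{eq:equal}
 \hat h_{L_1}(P_1(t))=a\,\hat h_{L_2}(P_2(t))+a'
\end{equation}
for all algebraic points $t$ of a dense Zariski open subset of $S$. Then $a'=0$,
and there are an isogeny $\varphi\colon\cA_1\to\cA_2$ and an integer $n\ge1$ such
that
\[
 \varphi(P_1)=nP_2\qquad\text{and}\qquad
 a\,\varphi^*L_2=n^2L_1\ \text{ in }\cN(\cA_1).
\]
\end{theorem}

The converse follows from the functoriality of the N\'eron--Tate height. Note
that we do not assume that $\cA_1$ and $\cA_2$ have the same dimension.

How much a canonical height remembers is a question that Kawaguchi and Silverman
\cite{KS} studied for endomorphisms of projective space. Its version for families
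with a marked point is central in the work of Baker--DeMarco \cite{BD} and
Favre--Gauthier \cite{FG} on polynomials. Theorem~\ref{thm:rigid} answers it for
abelian schemes.

The closest earlier results concern elliptic curves. For a non-isotrivial
elliptic surface the height of $P(t)$ vanishes on an infinite set of torsion
parameters. So the case $a'=0$ of Theorem~\ref{thm:rigid} for two such surfaces
follows from the theorems of Masser and Zannier \cite{MZ12,MZ14}; see
DeMarco--Mavraki \cite{DM20}. DeMarco and Mavraki \cite{DM24} later proved a
rigidity theorem for the measures attached to real linear combinations of
sections of an elliptic surface. K\"uhne \cite{Kuehne} compared such measures on
fibered products of elliptic schemes. If the relative dimension exceeds $\dim S$,
then the torsion parameters of a faithful section are not Zariski dense, by the
relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. Thus the zeros of
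the height are of no use in general. Our proof involves neither torsion points
nor points of small height on $\cA$.

The next theorem says that heights in a family satisfy no relations beyond the
evident ones.

\begin{theorem}\label{thm:open}
Let $P$ be a faithful section of $\cA\to S$ and let
$\lambda_1,\dots,\lambda_N\in\cN(\cA)$ be linearly independent. Then the closure
of
\[
 \bigl\{\bigl(\hat h_{\lambda_1}(P(t)),\dots,\hat h_{\lambda_N}(P(t))\bigr):
 t\in S(\Qbar)\bigr\}
\]
in $\RR^N$ has non-empty interior.
\end{theorem}

Applying this to a fibered power of $\cA$ gives a statement about the
Mordell--Weil lattices of the fibers. We write $\langle\cdot,\cdot\rangle_L$ for
the bilinear form of $\hat h_L$.

\begin{corollary}\label{cor:gram}
Let $L$ be symmetric and relatively ample on $\cA\ne0$. Let $P_1,\dots,P_r$ be
sections such that no non-trivial $\End(\cA/S)$-linear combination of them is
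constant. Then the Gram matrices $(\langle P_i(t),P_j(t)\rangle_L)_{i,j}$ with
$t\in S(\Qbar)$ are dense in some non-empty open set of real symmetric matrices.
In particular, the $r(r+1)/2$ functions
$t\mapsto\langle P_i(t),P_j(t)\rangle_L$ with $i\le j$ are algebraically
independent over $\RR$.
\end{corollary}

Over the projective line there is no need to leave the ground field. Densities in
the next theorem are taken with respect to the ordering of $\PP^1(K)$ by height,
and faithfulness refers to the base change to $\Qbar$.

\begin{theorem}\label{thm:rational}
Let $K\subset\Qbar$ be a number field and let $S\subset\PP^1_K$ be open and
non-empty. Suppose that all abelian schemes, line bundles and sections below are
defined over $K$.
\begin{enumerate}
\item[(i)] Let $P$ be a faithful section of $\cA\to S$, let
$\lambda\in\cN(\cA)$ be non-zero, and let $c\in\RR$. Then
$\{t\in S(K):\hat h_\lambda(P(t))=c\}$ has density zero.
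\item[(ii)] Let $\cA_i,L_i,P_i$ be as in Theorem~\ref{thm:rigid}. If
\eqref{eq:equal} holds on a subset of $S(K)$ of positive upper density, then the
conclusion of Theorem~\ref{thm:rigid} holds with $\varphi$ defined over $K$.
\end{enumerate}
\end{theorem}

The hypothesis on the field of definition is needed. Two complex conjugate
families over $\QQ(\sqrt{-1})$ have the same heights at all $t\in\QQ$, and they
need not be isogenous.

We should also say what these theorems do not give. Zhang's conjecture on small
specializations \cite{Zhang} predicts that, for a non-constant simple family of
relative dimension at least $2$ over a curve, the Gram determinants in
Corollary~\ref{cor:gram} stay away from $0$ outside a finite set. We do not prove
this. Our results show that the set of Gram matrices is large, but they do not
locate its boundary.

\subsection{Betti forms and their potentials}

Each $\lambda\in\cN(\cA)$ has a Betti form $\omega_\lambda$. This closed real
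$(1,1)$-form on $\cA(\CC)$ goes back to Mok \cite{Mok}; we recall it in
\S\ref{sec:betti}. It is semi-positive when $\lambda$ is ample. To compare two
heights we must allow indefinite classes, for which positivity gives no
information. The geometric input of the paper is the following theorem.

\begin{theorem}\label{thm:betti}
Let $P$ be a faithful section of $\cA\to S$ and let $\lambda\in\cN(\cA)$ be
non-zero.
\begin{enumerate}
\item[(i)] The form $P^*\omega_\lambda$ does not vanish identically on $S(\CC)$.
\item[(ii)] Suppose that $S$ is a curve and that $S,\cA,P,\lambda$ are defined
over $\Qbar\cap\RR$. Let $u\colon S(\CC)\to\RR$ be smooth and invariant under
complex conjugation, with $dd^cu=P^*\omega_\lambda$. Then $u$ is not constant on
any non-empty open subset of $S(\RR)$.
\end{enumerate}
\end{theorem}

The logarithm of $P$ defines a holomorphic family of affine subspaces of the
homology of a fiber. A potential for $P^*\omega_\lambda$ amounts to a lift of this
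family to a Heisenberg group. This is a concrete form of Hain's description of
archimedean heights by biextensions \cite{Hain}. The monodromy lifts as well. By a
theorem of Andr\'e \cite{Andre}, its Zariski closure contains lifts of all
translations, and so it contains the center. The center shifts the potential by
arbitrary constants, which is incompatible with the potential being constant.

To let the monodromy act, we treat a point and its complex conjugate as
independent variables. This device is due to Calabi \cite{Calabi}. It was used
for modular correspondences by Clozel and Ullmo \cite{CU}, and for Betti maps in
\cite{ACZ,DM24,Kuehne}.

\subsection{From heights to Betti forms}

A height is a sum over all places, and Theorem~\ref{thm:betti} speaks of one
place only. To isolate that place we restrict to a curve, choose a map $f$ to
$\PP^1$, and consider the points with
\[
 f(t)=\beta+r\eta\zeta .
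\]
Here $\beta$ and $r$ are fixed, $\zeta$ is a root of unity of large prime order,
and $\eta$ is an algebraic unit. In the limit the finite places do not see
$\eta$. At the infinite places $\eta$ changes the radius of a circle, and by
Jensen's formula the derivative of the height is an integral of the Betti form.
Dirichlet's unit theorem supplies enough radii. The Hilbert irreducibility theorem
of Dvornicich and Zannier \cite{DZ} then turns averages over fibers of $f$ into
heights of single points.

\subsection{General notation}

We take $\Qbar$ inside $\CC$, and $h$ denotes the absolute logarithmic Weil
height. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$
extends the usual one on $\QQ$, and $n_v=[K_v:\QQ_v]/[K:\QQ]$. We put
$dd^c=\frac{i}{\pi}\partial\dbar$, so that $dd^c\log|z|$ is the Dirac mass at $0$.
The closed disc in $\CC$ with center $z$ and radius $r$ is $D(z,r)$.

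Homomorphisms between the generic fibers of abelian schemes over $S$ extend to
$S$. So faithfulness and the space $\cN(\cA)$ do not change if we shrink $S$, and
we will do so freely.

\section{The Betti form and the canonical metric}\label{sec:betti}

Let $\Delta\subset S(\CC)$ be open and simply connected, and let $V_\ZZ$ be the
first integral homology group of the fibers above $\Delta$. There is a real
analytic isomorphism
\[
 \cA(\CC)|_\Delta\cong(V_\RR/V_\ZZ)\times\Delta
\]
that respects the group law on each fiber. Its first component $b$ is the Betti
map; see \cite[Proposition~B.2]{DGH}. Let $L$ be a symmetric, rigidified line
bundle on $\cA$. Its first Chern class on a fiber is an alternating form $E_L$ on
$V_\ZZ$ that is invariant under monodromy. The Betti form of $L$ is
\[
 \omega_L(X,Y)=E_L(db(X),db(Y)).
\]
We define $E_\lambda$ and $\omega_\lambda$ for $\lambda\in\cN(\cA)$ by linearity.
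A symmetric, algebraically trivial line bundle on an abelian variety has order at
most $2$. Hence $\lambda\mapsto E_\lambda$ is injective.

The rigidification singles out an isomorphism
\begin{equation}\label{eq:dup}
 [2]^*L\cong L^{\otimes4}.
\end{equation}
The next lemma is well known; compare \cite[\S2]{CGHX}.

\begin{lemma}\label{lem:metric}
There is a unique continuous metric on $L$ over $\cA(\CC)$ for which
\eqref{eq:dup} is an isometry. It is smooth and its curvature is $\omega_L$.
\end{lemma}

\begin{proof}
Start with a smooth metric $\|\cdot\|_0$ of curvature $\vartheta$, and put
$\|\cdot\|_{n+1}=([2]^*\|\cdot\|_n)^{1/4}$. The logarithm of
$\|\cdot\|_{n+1}/\|\cdot\|_n$ is $4^{-n}\chi\circ[2^n]$ for a fixed continuous
function $\chi$. As $\cA\to S$ is proper, the metrics converge locally uniformly.
The same estimate proves uniqueness.

The curvature of $\|\cdot\|_n$ is $4^{-n}[2^n]^*\vartheta$. In the coordinates
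$(b,s)$, the map $[2^n]$ is $(b,s)\mapsto(2^nb,s)$. So the terms that involve a
differential of $s$ are $O(2^{-n})$. The other terms converge weakly to their
averages over the torus, and these averages make up $\omega_L$. Thus the limit
metric has curvature current $\omega_L$. It is smooth by elliptic regularity.
\end{proof}

Suppose that the data are defined over a number field $K$. The same limit gives,
for every place $v$, a continuous \emph{canonical metric} $\|\cdot\|_v$ on $L$
over $\cA(K_v)$. If $x\in\cA(K)$ and $\xi$ is a non-zero vector in the fiber of
$L$ at $x$, then
\begin{equation}\label{eq:neron}
 \hat h_L(x)=-\sum_v n_v\log\|\xi\|_v;
\end{equation}
see \cite[\S9.5]{BG}.

\begin{lemma}\label{lem:decomp}
Let $P$ be any section of $\cA$. After shrinking $S$, there are an abelian
subscheme $\cB\subset\cA$, a faithful section $Q$ of $\cB$, and an integer
$n\ge1$ such that $nP-Q$ is constant. For all $\lambda\in\cN(\cA)$ we have
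$Q^*\omega_{\lambda|_\cB}=n^2P^*\omega_\lambda$.
\end{lemma}

\begin{proof}
The algebra $R=\End(\cA/S)\otimes\QQ$ is semisimple. The $f\in R$ for which $f(P)$
is constant form a left ideal, so this ideal is $R(1-e)$ for an idempotent $e$.
Choose $n\ge 1$ with $ne\in\End(\cA/S)$. Let $\cB$ be the image of $ne$ and put
$Q=(ne)(P)$. Then $nP-Q$ is constant. If $f\in\End(\cB/S)$ and $f(Q)$ is constant,
then $f\circ ne$ lies in $Re\cap R(1-e)=0$. So $f=0$. The last claim holds because
a constant section has locally constant Betti coordinates.
\end{proof}

\section{Monodromy of a faithful section}\label{sec:mono}

Let $\wS$ be the universal covering of $S(\CC)$ and $\Pi$ its group of deck
transformations. We trivialize the homology of the fibers over $\wS$ and write
$V=V_\ZZ\otimes\QQ$. For $s\in\wS$ let $F_s\subset V_\CC$ be the kernel of the map
from $V_\CC$ to the Lie algebra of the fiber. It depends holomorphically on $s$.
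By the Riemann relations, $F_s$ is isotropic for every $E_\lambda$. If $L_0$ is
ample, then the hermitian form $iE_{L_0}(x,\bar x)$ is definite on every $F_s$,
with a sign independent of $s$. It has the opposite sign on every
$\overline{F_s}$. Therefore
\begin{equation}\label{eq:transverse}
 V_\CC=F_s\oplus\overline{F_{s'}}\qquad\text{for all }s,s'\in\wS.
\end{equation}

Let $P$ be a section. From now on $b\colon\wS\to V_\RR$ denotes a lift of the
Betti coordinates of $P$. The affine subspace
\[
 \Lambda_s=b(s)+F_s\subset V_\CC
\]
is the preimage of a logarithm of $P$. So it depends holomorphically on $s$.
There is a homomorphism $\rho\colon\Pi\to V_\ZZ\rtimes\mathrm{GL}(V_\ZZ)$, whose
linear part is the monodromy of $\cA$, such that
\[
 b(\gamma s)=\rho(\gamma)b(s)\quad\text{and}\quad
 \Lambda_{\gamma s}=\rho(\gamma)\Lambda_s .
\]
Let $G$ be the Zariski closure of $\rho(\Pi)$ in $V\rtimes\mathrm{GL}(V)$.

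The following proposition is contained in Andr\'e's work \cite{Andre}. We deduce
the form we need from two standard theorems. The first is Deligne's theorem that
the monodromy representation on $V$ is semisimple \cite[4.2.6]{Deligne}. The
second is the theorem of the fixed part \cite{SZ,Andre}: the monodromy invariants
of an admissible variation of mixed Hodge structure form a constant subvariation.

\begin{proposition}\label{prop:mono}
If $P$ is faithful, then $G$ contains all translations of $V$.
\end{proposition}

\begin{proof}
Let $T\subset V$ be the space of translations in $G$. It is stable under $G$. The
quotient $G/T$ is the Zariski closure of the monodromy on $V$, so it is reductive.

Let $G$ act linearly on $W=V\oplus\QQ$ by extending its affine action on
$V\times\{1\}$. With $F^0W_s=F_s\oplus\CC\,(b(s),1)$, this is the admissible
variation attached to the $1$-motive $[\ZZ\to\cA]$ defined by $P$. Put
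$M=\Hom_\Pi(W,V)$. We claim that
\begin{equation}\label{eq:T}
 T=\{x\in V:\psi(x)=0\text{ for all }\psi\in M\}.
\end{equation}
Indeed, each $\psi\in M$ commutes with $G$, and translations act trivially on the
subspace $V$ of $W$. So $\psi(T)=0$. On the other hand, $G$ acts on $W/T$ through
the reductive group $G/T$. So there are $G$-equivariant maps
$W/T\cong(V/T)\oplus\QQ$ and $V/T\hookrightarrow V$. They give a $\psi\in M$ whose
kernel meets $V$ exactly in $T$. This proves \eqref{eq:T}.

By the theorem of the fixed part, $M$ is a mixed Hodge substructure of $\Hom(W,V)$
at every $s$. Hence $T$ is a subvariation of $V$ by \eqref{eq:T}. It is the
homology of an abelian subscheme $\cB$ of $\cA_\CC$. Let $\bar P$ be the image of
$P$ in $\cA_\CC/\cB$, and let $\bar b$ be the image of $b$ in $(V/T)_\RR$.

The invariants $(W/T)^\Pi$ form a constant mixed Hodge structure, which is an
extension of $\QQ(0)$ by the weight $-1$ structure $(V/T)^\Pi$. So they contain a
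real vector, independent of $s$, that lies in $F^0$ and maps to $1$. In $W/T$ the
only real vector in $F^0$ that maps to $1$ is $(\bar b(s),1)$. Thus $\bar b$ is
constant. After subtracting a rational invariant vector that maps to $1$, we see
that $\bar b\in(V/T)^\Pi_\RR+V/T$. A multiple of $\bar P$ therefore comes from a
point of the abelian variety with homology $(V/T)^\Pi$.

Abelian subvarieties and homomorphisms do not change under the base change from
$\Qbar$ to $\CC$. Hence all of this descends to $\Qbar$, and $\bar P$ is constant.
If $T\ne V$, then Poincar\'e's reducibility theorem gives a non-zero
$f\in\End(\cA/S)$ that factors through $\cA/\cB$. Then $f(P)$ is constant, contrary
to the hypothesis.
\end{proof}

\section{Proof of Theorem~\ref{thm:betti}}\label{sec:heis}

We keep the notation of \S\ref{sec:mono}. The section $P$ is faithful and
$E=E_\lambda$ is non-zero. The form $E$ may be degenerate.

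\subsection{Lifts to the Heisenberg group}

Let $H=V_\CC\times\CC$ with the group law
\[
 (x,a)(x',a')=\bigl(x+x',\,a+a'+\tfrac12E(x,x')\bigr).
\]
We identify $\CC$ with the central subgroup $\{0\}\times\CC$. Let $\mathrm{Sp}(E)$
be the group of linear automorphisms of $V_\CC$ that preserve $E$. The linear
algebraic group $J=H\rtimes\mathrm{Sp}(E)$ is defined over $\RR$. An element
$(k,A)\in J$ acts on $H$ by $(x,a)\mapsto k\cdot(Ax,a)$.

If $F\subset V_\CC$ is isotropic, then $F\times\{0\}$ is a subgroup of $H$. By a
\emph{lift} of the affine subspace $x+F$ we mean a coset
\[
 (x,a)(F\times\{0\})=\bigl\{\bigl(y,\,a+\tfrac12E(x,y)\bigr):y\in x+F\bigr\}.
\]
Two lifts of the same affine subspace differ by an element of $\CC$, and $J$ maps
lifts to lifts.

Suppose that $F$ and $F'$ are isotropic with $V_\CC=F\oplus F'$. Let
$\hL=(x,a)(F\times\{0\})$ and $\hL'=(x',a')(F'\times\{0\})$. The subspaces $x+F$
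and $x'+F'$ meet in a single point $y$. We define $\kappa(\hL,\hL')$ as the
difference of the two lifts above $y$, that is
\[
 \kappa(\hL,\hL')=a-a'+\tfrac12E(x-x',y).
\]
This is a regular function of $(x,a,F,x',a',F')$ on the locus where $F$ and $F'$
are complementary. For $z,z'\in\CC$ we have
\begin{equation}\label{eq:shift}
 \kappa(z\hL,z'\hL')=\kappa(\hL,\hL')+z-z'.
\end{equation}

\subsection{Potentials}

By \eqref{eq:transverse} we can choose $x(s)\in\Lambda_s$ holomorphically in $s$.
Each holomorphic function $a$ on $\wS$ then gives a holomorphic family of lifts
\[
 \hL_s=(x(s),a(s))(F_s\times\{0\}).
\]
Let $(b(s),\alpha(s))$ be the point of $\hL_s$ above $b(s)$. Thus
$\alpha=a+\frac12E(x,b)$.

\begin{lemma}\label{lem:potential}
We have
\begin{equation}\label{eq:dbar}
 \dbar\alpha=\tfrac12E(b,\dbar b)\qquad\text{and}\qquad
 dd^c(2\pi\im\alpha)=P^*\omega_\lambda .
\end{equation}
\end{lemma}

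\begin{proof}
The function $b-x$ is a smooth section of the holomorphic subbundle $(F_s)_s$. So
$\dbar b=\dbar(b-x)$ takes its values in $F_s$. As $F_s$ is isotropic,
$\dbar\alpha=\frac12E(x,\dbar b)=\frac12E(b,\dbar b)$. Adding the complex conjugate
equation gives $\dbar\alpha+\partial\bar\alpha=\frac12E(b,db)$. The exterior
derivative of the left side is $2i\,\partial\dbar\im\alpha$. That of the right side
is $P^*\omega_\lambda$.
\end{proof}

\begin{lemma}\label{lem:center}
Let $u\colon S(\CC)\to\RR$ be smooth with $dd^cu=P^*\omega_\lambda$. Then $u$ is
real analytic, and the lifts $\hL_s$ can be chosen with the following properties.
\begin{enumerate}
\item[(i)] We have $2\pi\im\alpha=u$ on $\wS$.
\item[(ii)] There is a homomorphism $\hat\rho\colon\Pi\to J(\RR)$ that lifts $\rho$
and satisfies $\hL_{\gamma s}=\hat\rho(\gamma)\hL_s$.
\item[(iii)] The Zariski closure $\widehat G$ of $\hat\rho(\Pi)$ in $J$ contains
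the central subgroup $\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:potential} the function $u-2\pi\im\alpha$ is pluriharmonic on
$\wS$. So it is the imaginary part of a holomorphic function, and we obtain (i) by
changing $a$. In particular $u$ is real analytic. Property (i) determines the
family of lifts up to a real constant.

Let $\gamma\in\Pi$ and let $g\in J(\RR)$ be a lift of $\rho(\gamma)$. A real
element of $J$ does not change the imaginary part of the last coordinate of a
point above $V_\RR$. Since $u(\gamma s)=u(s)$, the family
$s\mapsto g^{-1}\hL_{\gamma s}$ also satisfies (i). So exactly one choice of $g$
gives $g^{-1}\hL_{\gamma s}=\hL_s$ for all $s$. We call it $\hat\rho(\gamma)$. By
uniqueness $\hat\rho$ is a homomorphism.

The image of $\widehat G$ in $V_\CC\rtimes\mathrm{Sp}(E)$ is Zariski closed and
contains $\rho(\Pi)$. It contains $V_\CC$ by Proposition~\ref{prop:mono}. So for
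all $y,y'\in V_\CC$ the group $\widehat G$ contains elements $(y,\ast)$ and
$(y',\ast)$ of $H$. Their commutator is $(0,E(y,y'))$. As $E\ne0$, this proves
(iii).
\end{proof}

\subsection{Proof of part (i)}

Suppose that $P^*\omega_\lambda=0$ and apply Lemma~\ref{lem:center} with $u=0$. By
\eqref{eq:transverse} the function
\[
 (s,s')\mapsto\kappa\bigl(\hL_s,\overline{\hL_{s'}}\bigr)
\]
is defined on all of $\wS\times\wS$. It is holomorphic in $s$ and antiholomorphic
in $s'$. On the diagonal it equals $\alpha-\bar\alpha=0$. So it vanishes
identically.

Fix $s$. The function $g\mapsto\kappa(g\hL_s,\overline{\hL_s})$ is regular on a
Zariski open subset of $\widehat G$ that contains $\hat\rho(\Pi)$ and $\CC$. It
vanishes on $\hat\rho(\Pi)$, and hence on the whole open subset. But its value at
$z\in\CC$ is $z$, by \eqref{eq:shift}. This is a contradiction. \qed

\subsection{Proof of part (ii)}

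Choose the lifts $\hL_s$ as in Lemma~\ref{lem:center}. Suppose that $u$ is constant
on an open arc of $S(\RR)$, and lift this arc to an arc $I\subset\wS$.

Complex conjugation on the fibers above $I$ induces an involution $\iota$ of
$V_\ZZ$, which we extend $\CC$-linearly. For $s\in I$ we have
$\iota F_s=\overline{F_s}$. Since $\lambda$ and $P$ are real, there is
$y_0\in V_\ZZ$ with
\begin{equation}\label{eq:real}
 E(\iota y,\iota y')=-E(y,y')\qquad\text{and}\qquad
 \iota b(s)=b(s)+y_0\quad(s\in I).
\end{equation}
The first identity also holds for $E_{L_0}$ if $L_0$ is ample and real. So $\iota$
reverses the sign of the hermitian form $iE_{L_0}(x,\bar x)$. It follows that
$V_\CC=F_s\oplus\iota F_s$ for all $s\in\wS$.

By \eqref{eq:real} the map $(y,a)\mapsto(\iota y,-a)$ is an automorphism of $H$. We
put
\[
 \Phi(y,a)=(-y_0,0)(\iota y,-a)
 =\bigl(\iota y-y_0,\,-a-\tfrac12E(y_0,\iota y)\bigr).
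\]
This map sends lifts to lifts, and $\Phi(z\hL)=(-z)\Phi(\hL)$ for $z\in\CC$. The
function $k(s)=\kappa(\hL_s,\Phi\hL_s)$ is holomorphic on $\wS$. For $s\in I$, the
map $\Phi$ sends $(b,\alpha)$ to $(b,-\alpha-\frac12E(y_0,b))$. Hence
\begin{equation}\label{eq:k}
 k=2\re\alpha+\tfrac12E(y_0,b)+\tfrac{i}{\pi}u\qquad\text{on }I.
\end{equation}

We claim that $k$ is constant on $I$. Let $X$ be tangent to $I$ and let $X'$ be its
image under the complex structure. Complex conjugation sends $X'$ to $-X'$ and
preserves $u$. So $d\im\alpha(X')=0$. We evaluate the first equation of
\eqref{eq:dbar} at $X$ and take real parts. This gives
\[
 d\re\alpha(X)=\tfrac12E(b,db(X)).
\]
By \eqref{eq:real} the vector $db(X)$ is fixed by $\iota$, and so
$E(b,db(X))=-E(b+y_0,db(X))$. Therefore
$2\,d\re\alpha(X)=-\frac12E(y_0,db(X))$. Since $u$ is constant on $I$, the claim
follows from \eqref{eq:k}.

Thus $k$ is constant on $\wS$. Fix $s$. The function
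$g\mapsto\kappa(g\hL_s,\Phi g\hL_s)$ is regular on a Zariski open subset of
$\widehat G$ that contains $\hat\rho(\Pi)$ and $\CC$. It is constant on
$\hat\rho(\Pi)$, and hence on this open subset. But its value at $z\in\CC$ is
$k(s)+2z$, by \eqref{eq:shift}. This is a contradiction. \qed

\section{Heights along circles}\label{sec:circles}

In this section the section $P$ need not be faithful. We abbreviate
$h_\lambda(t)=\hat h_\lambda(P(t))$. Our goal is the following proposition.

\begin{proposition}\label{prop:open}
Let $\lambda_1,\dots,\lambda_N\in\cN(\cA)$ and suppose that the forms
$P^*\omega_{\lambda_1},\dots,P^*\omega_{\lambda_N}$ are linearly independent over
$\RR$. Then the closure of the image of
$(h_{\lambda_1},\dots,h_{\lambda_N})\colon S(\Qbar)\to\RR^N$ has non-empty
interior.
\end{proposition}

\subsection{Setup and notation}\label{ss:setup}

Until the end of \S\ref{ss:average}, let $S$ be a curve with smooth
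compactification $\overline S$. The space $\cN(\cA)$ is spanned by finitely many
symmetric line bundles that are very ample on the generic fiber. After shrinking
$S$, each of them is the pull-back of $\mathcal O(1)$ under a closed immersion
$\cA\to\PP^\ell\times S$.

Let $L$ be one of these bundles, and let $h(x)$ be the Weil height of the image of
$x\in\cA(\Qbar)$ in $\PP^\ell$. Fix an ample height $h_{\overline S}$ on
$\overline S$. The Silverman--Tate theorem, \cite[Theorem~A]{Silverman} or
\cite[Theorem~A.1]{DGH}, gives a constant $c$ with
\begin{equation}\label{eq:ST}
 |\hat h_L(x)-h(x)|\le c\max\{1,h_{\overline S}(t)\}
 \qquad\text{for all }t\in S(\Qbar)\text{ and }x\in\cA_t(\Qbar).
\end{equation}

Let $f\colon\overline S\to\PP^1$ be a morphism of degree $e\ge1$. Let
$B\subset\Qbar$ be the finite set that consists of the finite critical values of
$f$ and the finite values of $f$ on $\overline S\setminus S$. For
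$z\in\Qbar\setminus B$ we put
\[
 \bar h_\lambda(z)=\frac1e\sum_{f(t)=z}h_\lambda(t).
\]

Let $K$ be a number field over which all these data are defined. Let $K'/K$ be a
finite extension and let $\beta\in K'\setminus B$. For an embedding
$\sigma\colon K'\to\CC$ we let $B^\sigma$ be the set $B$ of the conjugate data. We
let $\mu_{\lambda,\sigma}$ be the push-forward under $f$ of $P^*\omega_\lambda$,
also formed for the conjugate data. It is a smooth signed measure on
$\CC\setminus B^\sigma$. Finally, we fix a rational number $r>0$ such that
$D(\sigma\beta,2r)\cap B^\sigma=\emptyset$ for all $\sigma$.

We call $\eta\in\Qbar$ \emph{admissible} if a positive power of $\eta$ is a unit of
$K'$ and $|\sigma\eta|\le2$ for all $\sigma$. Here $|\sigma\eta|$ does not depend
on the extension of $\sigma$ to $K'(\eta)$.

\subsection{The limit of the averages}\label{ss:average}

For a prime $m$ let $\zeta_m$ be a root of unity of order $m$.

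\begin{lemma}\label{lem:average}
Let $\lambda\in\cN(\cA)$ and let $\eta$ be admissible. Then the limit over the
primes
\[
 \Theta_\lambda(\eta)=\lim_{m\to\infty}\bar h_\lambda(\beta+r\eta\zeta_m)
\]
exists, and
\begin{equation}\label{eq:jensen}
 \Theta_\lambda(\eta)-\Theta_\lambda(1)=\frac1{e[K':\QQ]}\sum_\sigma
 \int_0^{\log|\sigma\eta|}
 \mu_{\lambda,\sigma}\bigl(D(\sigma\beta,r\exp y)\bigr)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
By linearity we may assume that $\lambda=L$ is one of the bundles of
\S\ref{ss:setup}. Let $x_n\colon\overline S\to\PP^\ell$ be the morphism that
extends $2^nP$. For $z\notin B$ put
\[
 \bar h_n(z)=\frac{1}{4^ne}\sum_{f(t)=z}h(x_n(t)).
\]
The numbers $z_m=\beta+r\eta\zeta_m$ have bounded height, and so do their preimages
under $f$. Applying \eqref{eq:ST} to $2^nP(t)$ gives
\begin{equation}\label{eq:approx}
 |\bar h_L(z_m)-\bar h_n(z_m)|\le c'4^{-n}
\end{equation}
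with $c'$ independent of $m$ and $n$. We first compute the limit of
$\bar h_n(z_m)$ for fixed $n$.

The line bundle $x_n^*\mathcal O(1)$ is generated by sections $X_0,\dots,X_\ell$.
At each place we give it the metric with $\max_j\|X_j\|=1$. Its norm under $f$ is a
line bundle on $\PP^1_K$. The fiber of the norm at $z\notin B$ is the tensor
product of the fibers at the points of $f^{-1}(z)$, and it carries the product
metric. Let $\xi$ be a nowhere vanishing section of the norm over the affine line.
Then
\begin{equation}\label{eq:norm}
 4^ne\,\bar h_n(z)=-\sum_v n_v\log\|\xi(z)\|_v,
\end{equation}
where $v$ runs over the places of any number field that contains $K(z)$.

\medskip\noindent\textbf{Finite places.}
Let $Y_0,\dots,Y_\ell$ be variables and write the norm of $\sum_jY_jX_j$ as
$(\sum_IQ_IY^I)\,\xi$ with $Q_I\in K[z]$. At each point this norm is a product of
non-zero linear forms. So the $Q_I$ have no common zero. By Gauss's lemma we have
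$-\log\|\xi(z)\|_v=\log\max_I|Q_I(z)|_v$ at every finite place.

Put $R_I(T)=Q_I(\beta+rT)\in K'[T]$ and let $|R_I|_v$ be its Gauss norm. We claim
that
\begin{equation}\label{eq:gauss}
 \max_I|R_I(\eta\zeta_m)|_v=\max_I|R_I|_v
\end{equation}
at all finite places of $K'(\eta,\zeta_m)$, once $m$ is large. The $R_I$ generate
the unit ideal of $K'[T]$. So outside a finite set of rational primes that does not
depend on $m$, both sides of \eqref{eq:gauss} are $1$. Above each of the remaining
places of $K'(\eta)$, choose $I$ with $|R_I|_v$ maximal and scale $R_I(\eta T)$ to
have Gauss norm $1$. Equality in \eqref{eq:gauss} can only fail if the residue of
$\zeta_m$ is a root of the reduction of this polynomial. For large $m$ that residue
has order $m$, so it is not a root. This proves the claim.

Thus for large $m$ the contribution of the finite places to $\bar h_n(z_m)$ is a
constant $c_n$ that depends neither on $m$ nor on $\eta$.

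\medskip\noindent\textbf{Infinite places.}
Put $U_{n,\sigma}=-4^{-n}\log\|\xi\|_\sigma$. This function is continuous on
$\CC\setminus B^\sigma$. Write $\mathrm{M}(U;z,r')$ for the mean of a function $U$
on the boundary of $D(z,r')$. For large $m$ the fields $K'(\eta)$ and
$\QQ(\zeta_m)$ are linearly disjoint. So the archimedean terms of \eqref{eq:norm}
are Riemann sums, and
\begin{equation}\label{eq:limitn}
 \lim_{m\to\infty}\bar h_n(z_m)=c_n+\frac1{e[K':\QQ]}\sum_\sigma
 \mathrm{M}(U_{n,\sigma};\sigma\beta,r|\sigma\eta|).
\end{equation}
By \eqref{eq:approx} the limit $\Theta_L(\eta)$ exists, and it is the limit of
\eqref{eq:limitn} as $n\to\infty$.

At $\sigma$, the metric on $L$ that is induced from $\PP^\ell$ is
$\exp(-\varepsilon)$ times the canonical metric, for a continuous function
$\varepsilon$ on the complex points of $\cA^\sigma$. The functions
$\varepsilon_n=4^{-n}\varepsilon\circ(2^nP)$ tend to $0$ locally uniformly. Let
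$f_*\varepsilon_n$ be the sum of $\varepsilon_n$ over the fibers of $f$. By
Lemma~\ref{lem:metric},
\[
 dd^c(U_{n,\sigma}-f_*\varepsilon_n)=\mu_{L,\sigma}
 \qquad\text{on }\CC\setminus B^\sigma .
\]
Jensen's formula on $D(\sigma\beta,2r)$ now shows that
\[
 \mathrm{M}(U_{n,\sigma};\sigma\beta,r|\sigma\eta|)
 -\mathrm{M}(U_{n,\sigma};\sigma\beta,r)
\]
tends to the integral in \eqref{eq:jensen} as $n\to\infty$. When we subtract the
formulas \eqref{eq:limitn} for $\eta$ and for $1$, the constant $c_n$ cancels. This
proves \eqref{eq:jensen}.
\end{proof}

To pass from averages to points we use \cite[Corollary~1]{DZ}. Let $k$ be a number
field and let $k^c$ be obtained by adjoining all roots of unity. Let
$\Psi\in k^c[T,Y]$ have positive degree in $Y$, and suppose that $\Psi(T^j,Y)$ is
irreducible in $k^c[T,Y]$ for all $j\ge1$. The result states that $\Psi(\zeta,Y)$
is then irreducible in $k^c[Y]$ for all but finitely many roots of unity $\zeta$.

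\begin{lemma}\label{lem:irred}
Let $\eta$ be admissible. For all large $m$, every $t$ with
$f(t)=\beta+r\eta\zeta_m$ satisfies
$h_\lambda(t)=\bar h_\lambda(\beta+r\eta\zeta_m)$ for all $\lambda\in\cN(\cA)$.
\end{lemma}

\begin{proof}
Put $k=K'(\eta)$ and $T=(f-\beta)/(r\eta)$. Let $\Psi(T,Y)$ be the minimal
polynomial of a primitive element of $k(S)/k(T)$ that is integral over $k[T]$.
Since $\beta\notin B$, the extension $\Qbar(S)/\Qbar(T)$ is unramified above $T=0$.
The extension $\Qbar(T^{1/j})/\Qbar(T)$ is totally ramified there. So the two are
linearly disjoint, and $\Psi(T^j,Y)$ is irreducible. By the result just quoted, for
large $m$ the points with $T=\zeta_m$ are conjugate over $k$. Conjugate points have
the same heights.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:open}}

We first reduce to a curve. A real $(1,1)$-form is determined by its restrictions
to complex tangent lines, and the tangent lines defined over $\Qbar$ are dense. So
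there are $N$ distinct points of $S(\Qbar)$, and an algebraic tangent line at each
of them, on which no non-trivial combination of the forms $P^*\omega_{\lambda_i}$
vanishes. By Bertini's theorem some irreducible curve over $\Qbar$ is smooth at
these points and has these tangent lines. The forms remain linearly independent on
its smooth locus. Hence we may assume that $S$ is a curve, and we shrink it as in
\S\ref{ss:setup}.

\medskip\noindent\textbf{Choice of $f$.}
Let $\omega=(P^*\omega_{\lambda_1},\dots,P^*\omega_{\lambda_N})$. In a local
coordinate, $\omega$ has a density $w$ with values in $\RR^N$. Choose
$t_1,\dots,t_N\in S(\Qbar)$ such that $w(t_1),\dots,w(t_N)$ is a basis of $\RR^N$.
Let $t_0\in S(\Qbar)$ be a further point. For large $d$ consider the affine space
\[
 \bigl\{f\in H^0(\overline S,\mathcal O(d\,t_0)):
 f(t_j)=j\text{ and }df(t_j)=0\text{ for }1\le j\le N\bigr\}.
\]
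By Riemann--Roch, for each $t\in\overline S\setminus\{t_0,\dots,t_N\}$ the
conditions $f(t)=j$ and $df(t)=0$ are independent on this space. So a general
member $f$ has the following properties. It has a pole at $t_0$, its ramification
index at $t_j$ is $2$, and all other points of $f^{-1}(j)$ are unramified and lie
in $S$.

Let $\delta\colon\CC\setminus B\to\RR^N$ be the density of $f_*\omega$ with respect
to Lebesgue measure. Near $t_j$ take a coordinate $y$ with $f=j+y^2$. Then for
$z=j+y^2$ we have
\[
 \delta(z)=\frac{w(y)+w(-y)}{4|z-j|}+O(1)\qquad\text{as }z\to j .
\]
So $\delta$ tends to infinity in $N$ linearly independent directions. In
particular, its image lies in no affine hyperplane of $\RR^N$.

\medskip\noindent\textbf{Choice of $\beta$ and $r$.}
Take $K$ to contain $\sqrt{-1}$ and let $K'/K$ have degree $N+1$. Let
$\sigma_0,\dots,\sigma_N$ be the embeddings of $K'$ that extend the inclusion
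$K\subset\CC$. They define $N+1$ distinct complex places. By weak approximation
there is $\beta\in K'\setminus B$ such that the vectors $\delta(\sigma_j\beta)$ are
affinely independent. For a sufficiently small rational $r>0$, the vectors
\[
 v_j=\int_{D(\sigma_j\beta,r)}f_*\omega
 =\pi r^2\bigl(\delta(\sigma_j\beta)+o(1)\bigr),\qquad 0\le j\le N,
\]
are affinely independent too, and $r$ satisfies the condition of
\S\ref{ss:setup}.

\medskip\noindent\textbf{Varying the unit.}
Let $\mathfrak h$ be the space of real vectors $(y_\sigma)_\sigma$ with
$y_{\bar\sigma}=y_\sigma$ and $\sum_\sigma y_\sigma=0$. Near $0\in\mathfrak h$
define a smooth map $\Xi$ to $\RR^N$ by
\[
 \Xi_i\bigl((y_\sigma)_\sigma\bigr)=\Theta_{\lambda_i}(1)+\frac1{e[K':\QQ]}
 \sum_\sigma\int_0^{y_\sigma}
 \mu_{\lambda_i,\sigma}\bigl(D(\sigma\beta,r\exp y)\bigr)\,dy .
\]
The terms for $\sigma$ and $\bar\sigma$ are equal. Consider the vector with entries
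$1$ at $\sigma_j,\bar\sigma_j$, entries $-1$ at $\sigma_0,\bar\sigma_0$, and $0$
elsewhere. The differential of $\Xi$ at $0$ maps it to a positive multiple of
$v_j-v_0$. So $\Xi$ is a submersion at $0$. It maps a small neighborhood $\Omega$
of $0$ onto an open subset of $\RR^N$.

By Dirichlet's unit theorem, the vectors $(\log|\sigma\eta|)_\sigma$ with $\eta$
admissible are dense in $\Omega$. By Lemmas~\ref{lem:average} and \ref{lem:irred},
the image under $\Xi$ of such a vector is a limit of values of
$(h_{\lambda_1},\dots,h_{\lambda_N})$. Thus $\Xi(\Omega)$ lies in the closure of
the set of these values. \qed

\section{Heights at rational points}\label{sec:rational}

Let $K$ be a number field and let $S$ be a non-empty open subset of the affine line
over $K$. In this section $\cA$, $P$ and $\lambda$ are defined over $K$. The next
lemma is the standard N\'eron model argument behind the theorems of Tate and Green.
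We will need no information on the functions $g_v$ near the singular fibers.

\begin{lemma}\label{lem:local}
There are $\delta\in\RR$, a finite set $\Sigma$ of places that contains the
infinite ones, and continuous functions $g_v\colon S(K_v)\to\RR$ for $v\in\Sigma$,
such that
\[
 \hat h_\lambda(P(t))=\delta\,h(t)+\sum_{v\in\Sigma}n_v
 \bigl(g_v(t)-\delta\log^+|t|_v\bigr)\qquad\text{for all }t\in S(K).
\]
If $v$ is infinite, then $g_v$ is the restriction of a smooth function on the
complex points of $S$ with $dd^cg_v=P^*\omega_\lambda$. If $v$ is real, then this
function is invariant under complex conjugation.
\end{lemma}

\begin{proof}
We may enlarge $\Sigma$ by putting $g_v=\delta\log^+|\cdot|_v$ at the new places.
So the statement is linear in $\lambda$, and we may assume that $\lambda=L$ is a
line bundle. Let $\cG\to\PP^1_K$ be the identity component of the N\'eron model of
the generic fiber of $\cA$; see \cite{BLR}. Replacing $P$ by a multiple only
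rescales the height and the form. So we may assume that $P$ extends to a section of
$\cG$.

As $\cG$ is regular, $L$ extends to a rigidified line bundle on $\cG$. The
isomorphism \eqref{eq:dup} is a rational section of
$[2]^*L\otimes L^{\otimes-4}$ on $\cG$. Its divisor is a combination of fibers,
since the fibers are integral. This divisor does not meet the zero section, so it
is zero. Thus \eqref{eq:dup} extends to $\cG$.

Fix an isomorphism $P^*L\cong\mathcal O(\delta)$ on $\PP^1_K$. Let $\xi$ be the
section of $P^*L$ that corresponds to the standard generator of
$\mathcal O(\delta)$ on the affine line, and put $g_v=-\log\|\xi\|_v$ for the
canonical metric. Choose $\Sigma$ such that $\cG$, $L$, $P$ and both isomorphisms
spread out over the projective line over the ring of $\Sigma$-integers, with $\cG$
a separated group scheme of finite type.

Let $v\notin\Sigma$ have valuation ring $\mathcal O_v\subset K_v$ and let
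$t\in S(K_v)$. Then $t$ extends to an $\mathcal O_v$-point of $\PP^1$. The group
$\cG_t(\mathcal O_v)$ is a compact subgroup of $\cA_t(K_v)$ that contains $P(t)$.
On this subgroup the model defines a second metric on $L$ for which \eqref{eq:dup}
is an isometry. The logarithm $\chi$ of the ratio of the two metrics is bounded and
satisfies $\chi(2x)=4\chi(x)$. So $\chi=0$, and $g_v(t)=\delta\log^+|t|_v$.

The formula now follows from \eqref{eq:neron}. The assertions on the infinite
places follow from Lemma~\ref{lem:metric}; invariance under conjugation is a
consequence of uniqueness.
\end{proof}

\section{Proof of Theorems~\ref{thm:rigid}, \ref{thm:open}, and
\ref{thm:rational}}

\begin{proof}[Proof of Theorem~\ref{thm:open} and Corollary~\ref{cor:gram}]
By Theorem~\ref{thm:betti}(i) the linear map $\lambda\mapsto P^*\omega_\lambda$ is
injective. So Theorem~\ref{thm:open} follows from Proposition~\ref{prop:open}.

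The hypothesis of the corollary says that $(P_1,\dots,P_r)$ is a faithful section
of the $r$-th fibered power of $\cA$. The functions $\langle x_i,x_j\rangle_L$ with
$i\le j$ are the heights of linearly independent classes on this fibered power. So
the corollary follows from the theorem.
\end{proof}

We need two more lemmas for the rigidity statements.

\begin{lemma}\label{lem:graph}
Let $\cA_i,L_i,P_i$ be as in Theorem~\ref{thm:rigid} and let $a\in\RR$. Let
$\cB\subset\cA_1\times_S\cA_2$ be an abelian subscheme with projections $p_1$ and
$p_2$. Suppose that a positive multiple of $(P_1,P_2)$ differs from a section of
$\cB$ by a constant section, and that $p_1^*L_1=a\,p_2^*L_2$ in $\cN(\cB)$. Then
$p_1$ and $p_2$ are isogenies and $a>0$. The quasi-isogeny
$\varphi_0=p_2p_1^{-1}$ satisfies $a\,\varphi_0^*L_2=L_1$, and
$P_2-\varphi_0(P_1)$ is constant.
\end{lemma}

\begin{proof}
If $p_i$ were not surjective, some non-zero $f\in\End(\cA_i/S)$ would vanish on
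$p_i(\cB)$. Then $f(P_i)$ would be constant. So both projections are surjective.
The classes $p_i^*L_i$ are thus nef and non-zero on the fibers, which forces $a>0$.

Let $\cB'$ be the identity component of $\ker p_2$. Then $p_1$ embeds $\cB'$ into
$\cA_1$, so $p_1^*L_1$ is relatively ample on $\cB'$. But this class equals
$a\,p_2^*L_2$, which is zero on $\cB'$. Hence $\cB'=0$ and $p_2$ is an isogeny. The
same argument applies to $p_1$. The remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:const}
Let $P$ be a faithful section of $\cA$, and let $L$ be symmetric and relatively
ample.
\begin{enumerate}
\item[(i)] If $Q$ is a constant section and $t\mapsto\langle P(t),Q(t)\rangle_L$
is a constant function on $S(\Qbar)$, then $Q$ is torsion.
\item[(ii)] If $S$ is a rational curve, then every constant section of $\cA$ is
torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be constant. After passing to a multiple, $Q=j(q)$ for a homomorphism
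$j\colon B_0\times S\to\cA$ and a point $q\in B_0(\Qbar)$. We may assume that $j$
has finite kernel. Let $\psi\colon\cA\to B_0^\vee\times S$ be the composite of the
polarization of $L$ with the dual of $j$. It is surjective. We regard $\psi(P)$ as
a morphism $S\to B_0^\vee$.

The image of this morphism lies in no translate of a proper abelian subvariety
$B_1$ of $B_0^\vee$. For otherwise, composing $\psi$ with a non-zero homomorphism
$B_0^\vee/B_1\to B_0$ and with $j$ would give a non-zero endomorphism that makes
$P$ constant. If $S$ is a rational curve, then the morphism is constant. So $B_0=0$,
which proves (ii).

In general, the differences of points of $\psi(P)(S(\Qbar))$ generate
$B_0^\vee(\Qbar)$. Up to a fixed non-zero factor, $\langle P(t),Q(t)\rangle_L$ is
the N\'eron--Tate pairing of $\psi(P(t))\in B_0^\vee(\Qbar)$ with $q$. Under the
hypothesis of (i), the point $q$ therefore pairs to zero with all of
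$B_0^\vee(\Qbar)$. So $q$ is torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We shrink $S$ so that \eqref{eq:equal} holds on $S(\Qbar)$. Put
$\cA=\cA_1\times_S\cA_2$, $P=(P_1,P_2)$ and
$\lambda=\mathrm{pr}_1^*L_1-a\,\mathrm{pr}_2^*L_2$. The function
$\hat h_\lambda\circ P$ is constant. So $P^*\omega_\lambda=0$ by
Proposition~\ref{prop:open} with $N=1$.

Let $\cB$ and $Q$ be as in Lemma~\ref{lem:decomp}. Then
$Q^*\omega_{\lambda|_\cB}=0$. Theorem~\ref{thm:betti}(i) gives $\lambda|_\cB=0$. By
Lemma~\ref{lem:graph} there is a quasi-isogeny $\varphi_0$ such that
$a\,\varphi_0^*L_2=L_1$ and such that $C=P_2-\varphi_0(P_1)\in\cA_2(S)\otimes\QQ$
is constant. Now \eqref{eq:equal} reads
\[
 a'=a\,\hat h_{L_2}(P_2(t)-C(t))-a\,\hat h_{L_2}(P_2(t))
 =a\,\hat h_{L_2}(C(t))-2a\,\langle P_2(t),C(t)\rangle_{L_2}.
\]
The height of a constant section does not depend on $t$. So
Lemma~\ref{lem:const}(i) shows that $C=0$ in $\cA_2(S)\otimes\QQ$, and hence
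$a'=0$. The theorem follows with $\varphi=n\varphi_0$ for a sufficiently divisible
$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
We may assume that $S$ lies in the affine line.

For part (i) we apply Lemma~\ref{lem:local}. Put
\[
 X=\prod_{v\in\Sigma}\PP^1(K_v)\qquad\text{and}\qquad
 X^\circ=\prod_{v\in\Sigma}S(K_v).
\]
When ordered by height, the points of $\PP^1(K)$ equidistribute in $X$ with respect
to a product of probability measures that are absolutely continuous with respect to
Haar measure; see \cite{Peyre}. So the upper density of the rational points in a
closed subset of $X$ is at most the measure of that subset. The closed set
$X\setminus X^\circ$ has measure zero.

Suppose that $\delta\ne0$. Then the solutions of $\hat h_\lambda(P(t))=c$ that lie
in a given compact subset of $X^\circ$ have bounded height. They are finite in
number by Northcott's theorem. For a suitable compact subset, all other solutions
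lie in a closed set of arbitrarily small measure. So the solutions have density
zero.

Suppose now that $\delta=0$. Then the solutions lie in the set
\[
 Z=\Bigl\{(t_v)_v\in X^\circ:\sum_{v\in\Sigma}n_vg_v(t_v)=c\Bigr\},
\]
which is closed in $X^\circ$. Let $v_0$ be the place given by $K\subset\CC$. By
Lemma~\ref{lem:center} the function $g_{v_0}$ is real analytic. It is not constant
on any connected component of $S(K_{v_0})$. This follows from
Theorem~\ref{thm:betti}(i) if $v_0$ is complex, and from
Theorem~\ref{thm:betti}(ii) if $v_0$ is real. Hence the level sets of $g_{v_0}$
have measure zero. By Fubini's theorem so does $Z$. The closed set
$Z\cup(X\setminus X^\circ)$ therefore has measure zero, and (i) follows.

For part (ii), define $\cA$, $P$ and $\lambda$ as in the proof of
Theorem~\ref{thm:rigid}. After shrinking $S$, let $\cB$ be the smallest abelian
subscheme of $\cA$ that contains a positive multiple $Q$ of $P$. It is defined over
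$K$. By Lemma~\ref{lem:const}(ii), applied to $P_1$ and to $P_2$, every constant
section of $\cA$ is torsion. So $Q$ is a faithful section of $\cB$. By hypothesis,
$\hat h_{\lambda|_\cB}\circ Q$ is constant on a subset of $S(K)$ of positive upper
density. Part (i) gives $\lambda|_\cB=0$.

Lemma~\ref{lem:graph} now provides a quasi-isogeny $\varphi_0$, defined over $K$,
with $a\,\varphi_0^*L_2=L_1$. The section $P_2-\varphi_0(P_1)$ is constant, hence
torsion. It follows that $a'=0$, and we take $\varphi=n\varphi_0$ for a
sufficiently divisible $n$.
\end{proof}

\begin{thebibliography}{CGHX21}

\bibitem[And92]{Andre}
Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the
fixed part, \emph{Compositio Math.} 82 (1992), 1--24.

\bibitem[ACZ20]{ACZ}
Y.~Andr\'e, P.~Corvaja, and U.~Zannier, The Betti map associated to a section of an
abelian scheme (with an appendix by Z.~Gao), \emph{Invent. Math.} 222 (2020),
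161--202.

\bibitem[BD13]{BD}
M.~Baker and L.~DeMarco, Special curves and postcritically finite polynomials,
\emph{Forum Math. Pi} 1 (2013), e3.

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge
University Press, 2006.

\bibitem[BLR90]{BLR}
S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron Models}, Springer, 1990.

\bibitem[Cal53]{Calabi}
E.~Calabi, Isometric imbedding of complex manifolds, \emph{Ann. of Math.} 58
(1953), 1--23.

\bibitem[CGHX21]{CGHX}
S.~Cantat, Z.~Gao, P.~Habegger, and J.~Xie, The geometric Bogomolov conjecture,
\emph{Duke Math. J.} 170 (2021), 247--277.

\bibitem[CU03]{CU}
L.~Clozel and E.~Ullmo, Correspondances modulaires et mesures invariantes,
\emph{J. Reine Angew. Math.} 558 (2003), 47--83.

\bibitem[Del71]{Deligne}
P.~Deligne, Th\'eorie de Hodge, II, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}
40 (1971), 5--57.

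\bibitem[DM20]{DM20}
L.~DeMarco and N.~M. Mavraki, Variation of canonical height and equidistribution,
\emph{Amer. J. Math.} 142 (2020), 443--473.

\bibitem[DM24]{DM24}
L.~DeMarco and N.~M. Mavraki, Elliptic surfaces and intersections of adelic
$\RR$-divisors, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem[DGH21]{DGH}
V.~Dimitrov, Z.~Gao, and P.~Habegger, Uniformity in Mordell--Lang for curves,
\emph{Ann. of Math.} 194 (2021), 237--298.

\bibitem[DZ07]{DZ}
R.~Dvornicich and U.~Zannier, Cyclotomic Diophantine problems (Hilbert
irreducibility and invariant sets for polynomial maps), \emph{Duke Math. J.} 139
(2007), 527--554.

\bibitem[FG22]{FG}
C.~Favre and T.~Gauthier, \emph{The Arithmetic of Polynomial Dynamical Pairs},
Annals of Mathematics Studies 214, Princeton University Press, 2022.

\bibitem[GH23]{GH}
Z.~Gao and P.~Habegger, The relative Manin--Mumford conjecture, arXiv:2303.05045.

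\bibitem[Gre89]{Green}
W.~Green, Heights in families of abelian varieties, \emph{Duke Math. J.} 58 (1989),
617--632.

\bibitem[Hai90]{Hain}
R.~Hain, Biextensions and heights associated to curves of odd genus,
\emph{Duke Math. J.} 61 (1990), 859--898.

\bibitem[KS07]{KS}
S.~Kawaguchi and J.~H. Silverman, Dynamics of projective morphisms having identical
canonical heights, \emph{Proc. London Math. Soc.} 95 (2007), 519--544.

\bibitem[K\"uh24]{Kuehne}
L.~K\"uhne, The relative Bogomolov conjecture for fibered products of elliptic
curves, \emph{J. Reine Angew. Math.} 808 (2024).

\bibitem[MZ12]{MZ12}
D.~Masser and U.~Zannier, Torsion points on families of squares of elliptic curves,
\emph{Math. Ann.} 352 (2012), 453--484.

\bibitem[MZ14]{MZ14}
D.~Masser and U.~Zannier, Torsion points on families of products of elliptic
curves, \emph{Adv. Math.} 259 (2014), 116--133.

\bibitem[Mok91]{Mok}
N.~Mok, Aspects of K\"ahler geometry on arithmetic varieties, in \emph{Several
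Complex Variables and Complex Geometry, Part 2}, Proc. Sympos. Pure Math. 52, Amer.
Math. Soc., 1991, 335--396.

\bibitem[Pey95]{Peyre}
E.~Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano,
\emph{Duke Math. J.} 79 (1995), 101--218.

\bibitem[Sil83]{Silverman}
J.~H. Silverman, Heights and the specialization map for families of abelian
varieties, \emph{J. Reine Angew. Math.} 342 (1983), 197--211.

\bibitem[SZ85]{SZ}
J.~Steenbrink and S.~Zucker, Variation of mixed Hodge structure, I,
\emph{Invent. Math.} 80 (1985), 489--542.

\bibitem[Tat83]{Tate}
J.~Tate, Variation of the canonical height of a point depending on a parameter,
\emph{Amer. J. Math.} 105 (1983), 287--294.

\bibitem[Zha98]{Zhang}
S.~Zhang, Small points and Arakelov theory, in \emph{Proceedings of the
International Congress of Mathematicians (Berlin, 1998)}, Doc. Math., Extra
Vol.~II, 217--225.

\end{thebibliography}
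\end{document}
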